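\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,bottom=2cm,top=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Heat and fractional kernels in variable negative curvature]{Global behavior of the heat kernel and of operators related to the fractional Laplacian in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the heat kernel of the universal cover of any closed negatively curved manifold, up to bounded factors, at all times and all pairs of points. The estimate is expressed through the Green functions of the Laplacian, and in constant curvature it is the estimate of Davies and Mandouvalos. It follows from a single asymptotic formula, valid uniformly as the distance tends to infinity or the time tends to zero or infinity. We deduce the space-time Martin boundary and sharp bounds for the Poisson kernel. We also prove that, in every $L^p$ norm, solutions of the heat equation, the fractional heat equation and the Caffarelli--Silvestre extension problem with compactly supported data behave as a mass function times the fundamental solution.
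\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{0.4em}

\section{Introduction}

Let $\M$ be a complete Riemannian manifold of dimension $n\geq2$, with Laplace--Beltrami operator $\Delta$, measure $\mu$, heat kernel $h_t(x,y)$ and a base point $o$. In $\mathbb R^n$, a solution of the heat equation eventually remembers nothing of its initial datum $f\in L^1$ except the mass $M=\int f\diff\mu$: for $1\le p\le\infty$,
\begin{equation}\label{euclid}
\|e^{t\Delta}f-M\,h_t(o,\cdot)\|_{p}=o\big(\|h_t(o,\cdot)\|_p\big)\qquad\text{as }t\to\infty .
\end{equation}
Results of this kind hold under non-negative Ricci curvature, both for the heat equation \cite{GPZ} and for two families of operators related to the fractional Laplacian \cite{P1}. They fail on hyperbolic spaces and other symmetric spaces of non-compact type \cite{Vaz,APZ,P1}. There $M$ has to be replaced by a quantity which depends on $p$ and, for non-radial data, on the point \cite{NRS,P2}. The same happens on trees and affine buildings \cite{P3,PT}.

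The results in negative curvature rely on exact harmonic analysis and on the precise knowledge of the kernel that it provides. The model is the estimate of Davies and Mandouvalos \cite{DM} on real hyperbolic space,
\begin{equation}\label{DM}
h_t(x,y)\asymp t^{-\frac n2}\,(1+d)\,(1+d+t)^{\frac{n-3}2}\,e^{-\rho^2t-\rho d-\frac{d^2}{4t}},
\end{equation}
where $d=d(x,y)$ and $\rho=\frac{n-1}2$. Sharp bounds and asymptotics are known on all symmetric spaces of non-compact type \cite{AJ,AO}, and \eqref{DM} extends to a class of manifolds whose curvature tends to $-1$ at infinity \cite{CH}.

When the curvature keeps varying, comparison theorems give upper and lower bounds which differ by exponential factors. The basic example, and the setting of this paper, is the following:
\begin{center}
\emph{$\M$ is the universal cover of a closed manifold of negative curvature.}
\end{center}
We scale the metric so that the sectional curvature is at most $-1$, and write $\lambda_0>0$ for the bottom of the spectrum of $-\Delta$. The sharpest pointwise result known to us is the local limit theorem of Ledrappier and Lim \cite{LL}, which followed work of Gou\"ezel and Lalley on random walks \cite{GL,Gou}: for \emph{fixed} $x$ and $y$, the limit
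\begin{equation}\label{LLT}
\varphi(x,y)=\lim_{t\to\infty}t^{3/2}e^{\lambda_0t}\,h_t(x,y)
\end{equation}
exists and is positive. This gives no information when $d$ grows with $t$. Yet that is where the heat is found, since Brownian motion escapes with linear speed \cite{Led}.

Our purpose is to describe $h_t(x,y)$ in all regimes. For $s\ge0$ let
\[
G_s(x,y)=\int_0^\infty e^{(\lambda_0-s^2)t}\,h_t(x,y)\diff t
\]
be the Green function of $-\Delta-\lambda_0+s^2$. For $s>0$ and $j\geq1$ set
\[
\kappa_j(s)=\kappa_j(s;x,y)=\Big(-\frac1{2s}\,\frac{\partial}{\partial s}\Big)^j\log G_s(x,y).
\]

\begin{theorem}\label{main}
Let $t>0$ and $d=d(x,y)\geq1$. The function $s\mapsto e^{s^2t}G_s(x,y)$ has a unique minimum point $s_*=s_*(t,x,y)$ in $[0,\infty)$. It satisfies $s_*\asymp d/t$ and $\kappa_2(s_*)\asymp t^3/d^2$. With constants depending only on $\M$,
\begin{equation}\label{bounds}
h_t(x,y)\,\asymp\,\frac{d}{t^{3/2}}\;e^{-\lambda_0t}\,\min_{s\geq0}\,e^{s^2t}\,G_s(x,y).
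\end{equation}
Moreover, uniformly as $d+t+t^{-1}\to\infty$,
\begin{equation}\label{asymp}
h_t(x,y)\,\sim\,\frac{e^{(s_*^2-\lambda_0)t}\,G_{s_*}(x,y)}{\sqrt{2\pi\,\kappa_2(s_*)}} .
\end{equation}
\end{theorem}

\begin{remark}
The range $d\le1$ is covered by the classical short-time expansion and by \eqref{LLT}. On hyperbolic space $G_s\asymp(1+s)^{\frac{n-3}2}e^{-(\rho+s)d}$, and \eqref{bounds} is \eqref{DM}. In general we shall see that $-\partial_s\log G_s\asymp d$ and $\varphi\asymp d\,G_0$. Hence \eqref{bounds} contains the Gaussian bounds
\[
e^{-Cd^2/t}\,\lesssim\,\frac{t^{3/2}e^{\lambda_0t}\,h_t(x,y)}{\varphi(x,y)}\,\lesssim\, e^{-cd^2/t}\qquad(t>0,\ d\geq1).
\]
\end{remark}

Let $\partial\M$ be the sphere at infinity. For $y\ne o$, let $\xi_y\in\partial\M$ be the endpoint of the ray from $o$ through $y$. The Martin kernels are $k_s(x,\xi)=\lim_{y\to\xi}G_s(x,y)/G_s(o,y)$; see \cite{AS,Anc,LL}.

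\begin{theorem}\label{ratio}
Fix $R>0$ and write $s_*=s_*(t,o,y)$. As $d(o,y)\to\infty$,
\begin{equation}\label{quot}
\frac{h_{t+\tau}(x,y)}{h_t(o,y)}\,\sim\, e^{(s_*^2-\lambda_0)\tau}\,k_{s_*}(x,\xi_y),
\end{equation}
uniformly for $t\geq d(o,y)/R$, $|\tau|\le R$ and $d(o,x)\le R$. Viewed as functions of $(\tau,x)\in(-\infty,0)\times\M$, the limits of these quotients along sequences $(t_j,y_j)$ with $t_j\to\infty$ are exactly $0$ and the functions
\[
e^{(s^2-\lambda_0)\tau}k_s(x,\xi)\quad(s\geq0,\ \xi\in\partial\M),
\qquad e^{-\lambda_0\tau}\,\frac{\varphi(x,y)}{\varphi(o,y)}\quad(y\in\M).
\]
\end{theorem}

The \emph{minimal} part of the space-time Martin boundary is given by separation of variables \cite{KT}; see \cite{DGP} for groups. Theorem \ref{ratio} gives all the limits and the sequences which lead to them. For random walks on trees and free groups, saddle point approximations and space-time boundaries were studied by Lalley \cite{La1,La2}, using algebraic equations for the Green function. These are the closest antecedents of \eqref{asymp} and \eqref{quot} outside symmetric spaces and buildings.

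We return to \eqref{euclid}. Besides the heat equation we consider, as in \cite{P1}, the extension problem of Caffarelli and Silvestre \cite{CS} and the fractional heat equation,
\[
\Delta v+\frac{1-2\sigma}{t}\,\partial_tv+\partial_t^2v=0\quad(0<\sigma<1),\qquad
\partial_tu+(-\Delta)^{\alpha/2}u=0\quad(0<\alpha<2).
\]
Their fundamental solutions are denoted by $Q_t^\sigma$ and $P_t^\alpha$. Define $s_p\geq0$ by
\begin{equation}\label{sp}
s_p^2=\lambda_0+\lim_{t\to\infty}t^{-1}\log\|h_t(o,\cdot)\|_p .
\end{equation}
In particular $s_1=\sqrt{\lambda_0}$. The \emph{$p$-mass function} of $f\in\mathcal C_c(\M)$ is
\[
M_pf(y)=\begin{cases}\displaystyle\int_\M f(x)\,k_{s_p}(x,\xi_y)\diff\mu(x),&1\le p<2,\\[10pt]
\displaystyle\int_\M f(x)\,\frac{\varphi(x,y)}{\varphi(o,y)}\diff\mu(x),&2\le p\le\infty .\end{cases}
\]

\begin{theorem}\label{mass}
Let $\psi_t$ be any of the kernels $h_t$, $Q^\sigma_t$, $P^\alpha_t$, and let $\mathcal K_t$ be its integral operator. For every $1\le p\le\infty$ and $f\in\mathcal C_c(\M)$,
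\[
\|\mathcal K_tf-M_pf\cdot\psi_t(o,\cdot)\|_p=o\big(\|\psi_t(o,\cdot)\|_p\big)\qquad\text{as }t\to\infty .
\]
\end{theorem}

We also obtain sharp bounds for $Q_t^\sigma$, and so for the Poisson kernel (Corollary \ref{poisson}).

To prove Theorem \ref{main} we invert the Laplace transform, which requires control of $G_\omega(x,y)$ for complex $\omega$, uniformly in the distance. The main step is to show that $G_\omega$ has no zeros near the positive axis and that its logarithm is Lipschitz in space, by solving the nonlinear equation which the logarithm satisfies. The second step is a decay estimate along vertical lines, which stays sharp both at the bottom of the spectrum and at high energy. The limit \eqref{LLT} and Ancona's inequality are inputs, and we do not reprove them. Theorem \ref{mass} then follows the scheme of \cite{APZ,P1,P2}: locate a critical region and study quotients of kernels inside it.

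\section{Preliminaries}

The letters $c,C$ stand for positive constants which may depend on $\M$ and on parameters declared fixed, but not on the variables. We write $A\lesssim B$ if $A\le CB$, $A\asymp B$ if $A\lesssim B\lesssim A$, and $A\sim B$ if $A/B\to1$. The deck group $\Gamma$ acts cocompactly, so local elliptic and parabolic estimates are uniform on $\M$. We put $H_t=e^{\lambda_0t}h_t$.

\subsection{Geometry}
For a complete unit speed geodesic $\gamma$, let $\gamma(\varpi(z))$ be the point of $\gamma$ nearest to $z$, and let $\Omega_a=\{\varpi\le a\}$. The function $\varpi$ is $1$-Lipschitz, and $\Omega_a$ is the image of a half-space under $\exp_{\gamma(a)}$. A \emph{cone} with vertex $w$ is the union of the rays from $w$ making an angle less than $\pi/4$ with a given direction. We use the following standard consequences of the curvature bound.
\begin{enumerate}
\item[(G1)] If the angle at $w$ between $x$ and $z$ is at least $\pi/4$, then $d(w,[x,z])\le C$.
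\item[(G2)] If $\varpi(x)\le a\le\varpi(z)$ and $\varpi(z)-\varpi(x)\geq1$, then $d(\gamma(a),[x,z])\le C$.
\end{enumerate}
A \emph{center} of a triangle is a point within distance $C$ of its three sides. The centers form a set of bounded diameter. By (G1), the point of $[x,y]$ nearest to $z$ is a center of the triangle $xyz$.

For a fixed pole $y$ we write $r=d(\cdot,y)$ and $D=\{r\geq1\}$. On $D$, the Hessian $A=\nabla^2r$ is bounded, and $A\geq1$ on the tangent spaces of the spheres. Also
\begin{equation}\label{third}
|\nabla\Delta r|\le C\quad\text{on }D .
\end{equation}
Indeed, differentiating the Riccati equation for $A$ shows that $B=\nabla A$ satisfies $(\nabla_{\partial_r}B)_{ijk}=-(a_i+a_j+a_k)B_{ijk}+O(1)$ in an eigenbasis of $A$ with eigenvalues $a_i$. The purely radial component of $B$ vanishes, so $\partial_r|B|\le-|B|+C$.

\subsection{The heat kernel}
Comparison with $\mathbb R^n$ gives $h_t(x,y)\le(4\pi t)^{-n/2}e^{-d^2/4t}$. For fixed $R$, the parabolic Harnack inequality \cite{LY} gives
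\begin{equation}\label{harnack}
h_t(x,y)\lesssim h_{t+\tau}(x',y)\qquad(t\geq1,\ R^{-1}\le\tau\le R,\ d(x,x')\le R).
\end{equation}
By \eqref{harnack} and parabolic regularity, the limit \eqref{LLT} is uniform on $\{d\le R\}$. Since $H_t(x,y)^2\le H_t(x,x)H_t(y,y)$, we get for $t\geq1$
\begin{equation}\label{diag}
H_t(x,y)\lesssim t^{-3/2}\ \text{ everywhere},\qquad H_t(x,y)\asymp t^{-3/2}\ \text{ if }d\le R .
\end{equation}
As there is no cut locus, the short-time expansion \cite{Kan,BA} gives
\begin{equation}\label{short}
H_t(x,y)=(4\pi t)^{-n/2}e^{-d^2/4t}\big(\beta(x,y)+O(te^t)\big)\qquad(t>0,\ d\le R),
\end{equation}
where $\beta$ is smooth and positive, and the error is measured in $C^2$ with respect to $x$. For $t\geq1$ this is simply a consequence of \eqref{diag}.

\subsection{Green functions}
Fix $S\geq2$, let $0\le s\le S$, and put $g_s=\min(G_s,1)$. By the bounds above, $G_s\asymp g_s$ for $d\geq1$, while $g_s\asymp1$ and $G_s\asymp G_0$ for $d\le R$. The singularity of $G_0$ is integrable, and $G_0\to0$ uniformly as $d\to\infty$. By Harnack's inequality, $g_s(x,y)$ changes by a bounded factor when $x$ or $y$ moves a bounded distance.

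\begin{theorem}[Ancona's inequality \cite{Anc,LL}]
Fix $R$. For $0\le s\le S$,
\begin{equation}\label{ancona}
g_s(x,y)\asymp g_s(x,w)\,g_s(w,y)\qquad\text{whenever }d(w,[x,y])\le R .
\end{equation}
\end{theorem}

This is due to Ancona for $s$ away from $0$. Uniformity down to $s=0$ is proved in \cite{LL}, following \cite{Gou}. The usual statement, with $w$ on $[x,y]$ and away from the endpoints, gives \eqref{ancona} by Harnack's inequality. Since $g_0\to0$, it follows that $g_0\lesssim e^{-cd}$. It also follows that
\begin{equation}\label{tripod}
\frac{g_s(x,z)\,g_s(z,y)}{g_s(x,y)}\asymp g_s(w,z)^2\le1\qquad\text{if $w$ is a center of }xyz .
\end{equation}

The integral defining $G_\omega$ is holomorphic for $|\arg\omega|<\pi/4$, and $|G_\omega|\le G_{\sqrt{\re\omega^2}}$. The function $G_\omega(\cdot,y)$ is the only solution of $(\Delta+\lambda_0-\omega^2)u=0$ in $L^2(D)$ with its boundary values. Indeed, if $u$ is such a solution vanishing on $\partial D$, testing against $\chi^2\bar u$ gives $\re(\omega^2)\int|\chi u|^2\le\int|\nabla\chi|^2|u|^2$ for every cutoff function $\chi$, so $u=0$.

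For $s\ge 0$ and a pole $y$, we shall use the operator
\[
\LL u=\frac{(\Delta+\lambda_0-s^2)\big(u\,G_s(\cdot,y)\big)}{G_s(\cdot,y)}=\Delta u+2\langle\nabla\log G_s(\cdot,y),\nabla u\rangle .
\]
It is symmetric with respect to $G_s(\cdot,y)^2\diff\mu$. Local estimates on balls of radius $(8+s)^{-1}$ show that its drift is $O(1+s)$ on $\{r\geq1/4\}$, for all $s\geq0$.

Finally, for $s>0$ the numbers $\kappa_j(s)$ are the cumulants of the probability density
\begin{equation}\label{density}
t\longmapsto e^{-s^2t}H_t(x,y)/G_s(x,y).
\end{equation}
We put $W_s=-\partial_s\log G_s=2s\,\kappa_1(s)$. The semigroup property gives
\begin{equation}\label{mean}
\kappa_1(s;x,y)=\int_\M N_{xy}\diff\mu,\qquad N_{xy}(z)=\frac{G_s(x,z)\,G_s(z,y)}{G_s(x,y)} .
\end{equation}

\section{The Green function with a real parameter}\label{real}

In this section $S$ is fixed and $s\le S$. The arguments adapt those of \cite{AS,Anc,GL,Gou,LL}. We give them in the form required later.

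\begin{lemma}\label{cones}
Let $\mathcal C$ be a cone with vertex $w$, and let $0<s\le S$.
\begin{enumerate}
\item[(i)] $\int_{\mathcal C}g_s(w,\cdot)^2\diff\mu\asymp\int_\M g_s(w,\cdot)^2\diff\mu\asymp1/s$.
\item[(ii)] $W_s(x,y)\asymp d$ for $d\geq1$. Hence, for $0\le s\le s'\le S$ and $d\geq1$,
\begin{equation}\label{compare}
e^{-C(s'-s)d}\le G_{s'}(x,y)/G_s(x,y)\le e^{-c(s'-s)d}.
\end{equation}
\item[(iii)] $\int_{B(w,\ell)}g_0(w,\cdot)^2\diff\mu\lesssim\ell$ for $\ell\geq1$. There are $\delta>0$ and $\ell_0\geq1$ such that, for $\ell\geq\ell_0$, the integral of $g_0(w,\cdot)^2$ over $\mathcal C\cap\{\delta\ell\le d(w,\cdot)\le\ell/2\}$ is $\gtrsim\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $y$ with $d(w,y)=1$. By \eqref{diag}, $\kappa_1(s;w,y)\asymp1/s$. The functions $N_{wy}$ and $g_s(w,\cdot)^2$ are comparable outside $B(w,3)$, and both have integral $\asymp1$ on that ball. This gives the integral over $\M$.

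For the cone, we may assume by cocompactness that its vertex and axis lie near a given vertex and axis. Then $\mathcal C\supset U\cap\M$ for a fixed open subset $U$ of $\M\cup\partial\M$ which meets $\partial\M$. Every $\Gamma$-orbit in the compact space $\M\cup\partial\M$ accumulates at every point of $\partial\M$, so finitely many translates of $U$ cover this space. By Harnack's inequality the integrals over these translates are comparable.

(ii) Cut $[x,y]$ into $O(d)$ segments of length at most $1$. By \eqref{tripod} and (i),
\begin{equation}\label{slab}
\int_EN_{xy}\diff\mu\lesssim1/s
\end{equation}
if $E$ is the set of points whose nearest point in $[x,y]$ lies in one such segment. The singularities at $x$ and $y$ contribute $O(1)$. Thus $\kappa_1\lesssim d/s$.

Conversely, at each point $w\in[x,y]$ at integer distance from $x$, take a cone whose axis is orthogonal to $[x,y]$. If $z$ lies in it, then $w$ is a center of $xyz$ by (G1). So these cones have bounded overlap, and each contributes $\gtrsim1/s$ to \eqref{mean}.

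(iii) On $B(w,\ell)$ we have $g_0\asymp g_{1/\ell}$ by \eqref{compare}, so the upper bound follows from (i). Now take $s=b/\ell$ with $b$ a large constant. The integral of $g_s^2$ over $\mathcal C$ is at least $c/s$. Over the complement of $B(w,\ell/2)$ it is at most $Ce^{-cb}\int g_{s/2}^2\le Ce^{-cb}/s$. Over $B(w,\delta\ell)$ it is at most $C(1+\delta\ell)$. Choose $b$, then $\delta$, then $\ell_0$, and use $g_0\geq g_s$.
\end{proof}

\begin{lemma}\label{half}
There is $L\geq4$ with the following property. Let $\gamma$ be a geodesic, $a\in\mathbb R$ and $0\le s\le S$. Let $G_s^\Omega$ be the Dirichlet Green function of the interior $\Omega$ of $\Omega_{a+L}$.
\begin{enumerate}
\item[(i)] $G_s^\Omega(x,z)\geq\frac12G_s(x,z)$ for $x,z\in\Omega_{a+1}$.
\item[(ii)] If $\varpi(y)\geq a+L+1$, and $u\geq0$, $\LL u\le0$ in $\Omega$, then $\inf_{\Omega_a}u\gtrsim\inf_{B(\gamma(a),1)}u$.
\end{enumerate}
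\end{lemma}

\begin{proof}
Put $w=\gamma(a)$ and $w'=\gamma(a+L)$.

(i) On $\partial\Omega$, (G2) and \eqref{ancona} give $G_s(\cdot,z)\lesssim G_s(\cdot,w')\,g_s(w',w)\,g_s(w,z)$. The function $G_s(\cdot,z)-G_s^\Omega(\cdot,z)$ is the smallest non-negative solution in $\Omega$ with boundary values $G_s(\cdot,z)$, so it obeys this bound throughout $\Omega$. By \eqref{ancona} and \eqref{tripod}, its value at $x$ is at most
\[
C\,g_s(x,w)\,g_s(w,w')^2\,g_s(w,z)\le Ce^{-cL}\,G_s(x,z),
\]
with constants independent of $L$. Take $L$ large.

(ii) Let $m=\inf_{B(w,1)}u$. The supersolution $u\,G_s(\cdot,y)$ dominates $c\,m\,G_s(w,y)\,G_s^\Omega(\cdot,w)$ on $\partial B(w,1)$. By the maximum principle on an exhaustion, it does so on $\Omega\smallsetminus B(w,1)$. On $\Omega_a$ the latter function is $\gtrsim m\,G_s(\cdot,y)$, by (i) and \eqref{ancona}.
\end{proof}

\begin{lemma}\label{strong}
\textup{(i)} Let $0\le s\le S$ and $b\geq a+1$. If $x,x'\in\Omega_a$ and $\varpi(y),\varpi(y')\geq b$, then
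\[
\frac{G_s(x,y')\,G_s(x',y)}{G_s(x,y)\,G_s(x',y')}=1+O\big(e^{-c(b-a)}\big).
\]
\textup{(ii)} Let $0<s\le S$. If $w\in[x,y]$ is at distance at least $2$ from $x$ and $y$, and $d(x,x')\le1$, then
\[
\|N_{x'y}-N_{x'w}-N_{wy}\|_1\lesssim1/s .
\]
\end{lemma}

\begin{proof}
(i) The function $u=G_s(\cdot,y')/G_s(\cdot,y)$ satisfies $\LL u=0$ on $\Omega_{b-1}$, and its values there are mutually comparable by \eqref{ancona}. Let $a'+L\le b-1$. Apply Lemma \ref{half}(ii) and the local Harnack inequality to $\sup_{\Omega_{a'+L}}u-u$ and to $u-\inf_{\Omega_{a'+L}}u$. This gives $\osc_{\Omega_{a'}}u\le(1-c)\osc_{\Omega_{a'+L}}u$, and we iterate.

(ii) Let $\gamma$ run from $x$ to $y$, with $\gamma(0)=w$. We treat $\{\varpi\le0\}$; the other half is handled in the same way. There $N_{wy}$ has integral $O(1/s)$, by \eqref{slab}. For $j\ge0$, let $E_j$ be the set of $z$ with $-j-1<\max(\varpi(z),\varpi(x))\le-j$. As in \eqref{slab}, both $N_{x'y}$ and $N_{x'w}$ have integral $O(1/s)$ on $E_j$. If $j\geq2$ and $z\in E_j$, then $z,x'\in\Omega_{1-j}$, and (i) gives
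\[
\frac{N_{x'y}(z)}{N_{x'w}(z)}=\frac{G_s(z,y)\,G_s(x',w)}{G_s(z,w)\,G_s(x',y)}=1+O(e^{-cj}).
\]
Sum over $j$.
\end{proof}

\begin{corollary}\label{edge}
Let $W_0=2\sqrt\pi\,\varphi/G_0$. Then $W_s(x,y)\sim W_0(x,y)$ as $s\to0$, uniformly for $d\geq1$. In particular $W_0\asymp d$.
\end{corollary}

\begin{proof}
By \eqref{LLT}, $-\partial_sG_s=2s\int_0^\infty te^{-s^2t}H_t\diff t\to2\sqrt\pi\,\varphi$. So $W_s\to W_0$ uniformly on $\{1\le d\le2R\}$, for each $R\geq 2$. Lemma \ref{strong}(ii) gives $|W_s(x,y)-W_s(x,w)-W_s(w,y)|\le C$, and this passes to $s=0$. Cutting a long geodesic into pieces of length between $R$ and $2R$, we find
\[
\limsup_{s\to0}\ \sup_{d\geq1}\ |W_s-W_0|/d\le2C/R .
\]
Let $R\to\infty$ and use Lemma \ref{cones}(ii).
\end{proof}

\section{The Green function with a complex parameter}

For complex vectors, $\langle\cdot,\cdot\rangle$ denotes the bilinear extension of the metric and $|\cdot|$ the Hermitian norm.

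\subsection{A zero-free region at bounded energy}

\begin{proposition}\label{low}
Fix $S$. There is $\varepsilon>0$ such that, for $0<s\le S$ and $|\omega-s|\le\varepsilon s$, we have $G_\omega(\cdot,y)=G_s(\cdot,y)\,e^{v}$ on $D$, where $v$ is holomorphic in $\omega$ and
\[
|\nabla v|\lesssim|\omega-s|,\qquad |v|\lesssim|\omega-s|\,r .
\]
\end{proposition}

\begin{proof}
We first invert $\LL$ on $D$. For $\phi\in C(\partial D)$, let $\mathcal E\phi$ be the limit as $R\to\infty$ of the $\LL$-harmonic functions on $\{1<r<R\}$ with boundary values $\phi$ and $0$. Then $|\mathcal E\phi|\le\sup|\phi|$. For $F\in L^\infty(D)$ put
\[
u(x)=\int_DN_{xy}\,F\diff\mu,\qquad\mathcal GF=u-\mathcal E(u|_{\partial D}).
\]
Then $-\LL\mathcal GF=F$, and $\mathcal GF=0$ on $\partial D$.

For $x,x'\in D$ with $d(x,x')\le1$ we have $\|N_{xy}-N_{x'y}\|_1\lesssim1/s$. If $r(x)\le4$, this follows from Lemma \ref{cones}(ii). Otherwise take $w\in[x,y]$ with $d(x,w)=2$, apply Lemma \ref{strong}(ii) to $x$ and to $x'$, and note that $\|N_{xw}\|_1+\|N_{x'w}\|_1\lesssim1/s$. Also $|u|\lesssim\|F\|_\infty/s$ on $\partial D$. So the oscillation of $\mathcal GF$ on unit balls is $O(\|F\|_\infty/s)$. The drift of $\LL$ is bounded, and interior and boundary $W^{2,q}$ estimates with $q>n$ yield
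\begin{equation}\label{key}
\|\nabla\mathcal GF\|_\infty\lesssim s^{-1}\|F\|_\infty .
\end{equation}

Next, on $\{\frac12\le r\le2\}$ we have, by \eqref{diag},
\[
|G_\omega-G_s|\le|\omega^2-s^2|\int_0^\infty te^{-s^2t/2}H_t\diff t\lesssim|\omega-s| .
\]
By elliptic regularity, for small $\varepsilon$ the function $\phi=\log(G_\omega/G_s)$ has norm $O(|\omega-s|)$ in $C^2(\partial D)$. Hence $\|\nabla\mathcal E\phi\|_\infty\lesssim|\omega-s|$.

Consider the functions $v\in C^1(D)$ with $v=\phi$ on $\partial D$ and $\|\nabla v\|_\infty\le B|\omega-s|$, with the distance $\|\nabla(v-v')\|_\infty$, and the map
\[
v\longmapsto\mathcal E\phi+\mathcal G\big[\langle\nabla v,\nabla v\rangle-(\omega^2-s^2)\big].
\]
By \eqref{key}, the gradient of the image is at most $C(1+B^2\varepsilon)|\omega-s|$, and the Lipschitz constant of the map is at most $CB\varepsilon$. For $B=2C$ and $\varepsilon$ small there is a fixed point $v$. It satisfies $\LL e^v=(\omega^2-s^2)e^v$.

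Thus $G_se^v$ solves the same boundary value problem as $G_\omega$. For small $\varepsilon$, \eqref{compare} gives $|G_se^v|\le G_{s/2}\in L^2(D)$, so the two functions agree. Finally, the zero-free function $G_\omega/G_s$ has a logarithm which is continuous in $(\omega,x)$, holomorphic in $\omega$ and zero at $\omega=s$. This logarithm equals $v$ on $\partial D$, hence on $D$.
\end{proof}

\subsection{A zero-free region at high energy}
The constants in \eqref{ancona} deteriorate as $s\to\infty$. We use the convexity of spheres instead, through a complex variant of the gradient estimate of Cheng and Yau \cite{CY}.

\begin{proposition}\label{high}
There is $S$ such that, for $s\geq S$ and $|\omega-s|\le\frac14\sqrt s$,
\[
G_\omega(\cdot,y)=\omega^{\frac{n-3}2}\,e^{-\omega r+v_\omega}\quad\text{on }D,
\]
where $v_\omega$ is holomorphic in $\omega$ and $|v_\omega|\lesssim r$. For fixed $R$, $v_\omega-v_s=O(1/s)$ on $\{1\le r\le R\}$.
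\end{proposition}

\begin{proof}
Take the Laplace transform of \eqref{short} for $1\le r\le R$. The main term is $\beta$ times the euclidean Green function, which is $c_n\omega^{\frac{n-3}2}r^{\frac{1-n}2}e^{-\omega r}(1+O(1/s))$. The error is $O\big(s^{\frac{n-5}2}e^{-r\sqrt{\re\omega^2-1}}\big)$, and $\sqrt{\re\omega^2-1}=\re\omega+O(1)$. This proves the proposition for bounded $r$, and shows that $v_\omega$ is bounded in $C^2(\partial D)$.

Now let $R>2$ be arbitrary; the constants below do not depend on it. For $0\le\tau\le1$, solve
\begin{gather*}
\Delta u=\big(\omega^2-(1-\tau)\,\omega\,\Delta r-\tau\lambda_0\big)u\quad\text{on }\{1<r<R\},\\
u=e^{-\omega+\tau v_\omega}\ \text{ on }\{r=1\},\qquad\partial_ru=-\omega u\ \text{ on }\{r=R\}.
\end{gather*}
For large $s$, both $\omega$ and the potential have positive real part. So there is a unique solution, and it depends continuously on $\tau$ in $C^\infty$. For $\tau=0$ it is $e^{-\omega r}$. If $u$ has no zeros, write $u=e^{-\omega r+v}$ with $v=\tau v_\omega$ on $\partial D$. Then $\partial_rv=0$ on $\{r=R\}$, and
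\begin{equation}\label{ric}
(\Delta-2s\,\partial_r)v=F:=\tau(\omega\Delta r-\lambda_0)+2(\omega-s)\,\partial_rv-\langle\nabla v,\nabla v\rangle .
\end{equation}
Let $m=\max|\nabla v|$. We claim that $m\le\frac14\sqrt s$ implies $m\le C_0$, with $C_0$ depending only on $\M$. By \eqref{third}, the assumption gives
\[
|F|\lesssim s,\qquad|\nabla F|\le Cs+\sqrt s\,|\nabla^2v| .
\]
We may suppose $m>0$, and we consider where the maximum is attained.

On $\{r=R\}$ the boundary condition gives $\partial_r|\nabla v|^2=-2\nabla^2r(\nabla v,\nabla\bar v)\le-2|\nabla v|^2$. So the maximum is not attained there.

For $\{r=1\}$, extend the boundary values to a function $\tilde v$ which is bounded in $C^2$ and supported in $\{r\le2\}$. Then $(\Delta-2s\partial_r)(v-\tilde v)=O(s)$, whereas $(\Delta-2s\partial_r)r\le-s$. The maximum principle, applied to real and imaginary parts, gives $|v-\tilde v|\le C(r-1)$. Hence $|\nabla v|\le C$ on $\{r=1\}$.

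At an interior maximum, Bochner's formula for $\Delta-2s\partial_r$ gives
\[
0\geq|\nabla^2v|^2+(\mathrm{Ric}+2s\nabla^2r)(\nabla v,\nabla\bar v)-m|\nabla F| ,
\]
and therefore
\[
\tfrac12|\nabla^2v|^2+2s\,(m^2-|\partial_rv|^2)\le Csm+\tfrac12sm^2 .
\]
This shows first that $|\nabla^2v|\lesssim s$ at that point. Then \eqref{ric} gives $|\partial_rv|\le C$, and the same inequality gives $\frac32m^2\le C+Cm$. The claim is proved.

Suppose $\frac14\sqrt s>C_0$. The set of $\tau$ for which $u$ has no zeros and $m\le C_0$ contains $0$. It is closed, since the gradient bound keeps $u$ away from zero, and it is open by the claim. So it contains $1$. Letting $R\to\infty$ along a subsequence, we get a solution $e^{-\omega r+v}$ of $(\Delta+\lambda_0-\omega^2)u=0$ on $D$ with $|\nabla v|\le C_0$. For large $s$ it lies in $L^2(D)$, so it equals $\omega^{\frac{3-n}2}G_\omega$. Holomorphy follows as in Proposition \ref{low}.
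\end{proof}

By Cauchy's estimate, $W_s=d\,(1+O(s^{-1/2}))$ for large $s$. Together with Lemma \ref{cones}, this gives
\begin{equation}\label{Wall}
W_s(x,y)\asymp d\qquad(s>0,\ d\geq1).
\end{equation}
In particular \eqref{compare} holds for all $0\le s\le s'$.

\subsection{Decay along vertical lines}

\begin{proposition}\label{decay}
Let $s>0$, $\theta\in\mathbb R$ and $\omega^2=s^2+i\theta$. For $d\geq1$,
\[
|G_\omega(x,y)|\le G_s(x,y)\,\exp\Big(-c\,d\,\min\big(\theta^2s^{-3},\,|\theta|^{1/2}\big)\Big).
\]
\end{proposition}

\begin{proof}
Let $\theta\ne0$ and $\ell=\min(s^{-1},|\theta|^{-1/2})$. The minimum in the statement is $\theta^2\ell^3$, and $\theta^2\ell^4\le1$. The function $\Phi=G_\omega(\cdot,y)/G_s(\cdot,y)$ satisfies $|\Phi|\le1$ and $\LL\Phi=i\theta\Phi$. If $\Psi$ is a constant multiple of $\Phi$ and $u=1-|\Psi|^2$, then
\begin{equation}\label{ueq}
\LL u\le0,\qquad(\ell^{-2}-\LL)u=\ell^{-2}u+2|\nabla\Psi|^2 .
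\end{equation}

We begin with an energy bound. Let $A$ be a bounded set away from $y$ on which $|\Psi|\le1$. Let $\nu$ be the probability measure on $A$ proportional to $G_s(\cdot,y)^2\diff\mu$. Assume that $\chi=\ell^{-1}d(\cdot,\M\smallsetminus A)$ satisfies $\chi\le1$ and $\int\chi\diff\nu\geq c_0$. Multiply $\LL\Psi=i\theta\Psi$ by $\chi\bar\Psi$, integrate by parts and take imaginary parts:
\[
|\theta|\int\chi|\Psi|^2\diff\nu\le\ell^{-1}\int|\nabla\Psi|\diff\nu .
\]
With $I=\int(u+\ell^2|\nabla\Psi|^2)\diff\nu$, this gives $|\theta|\ell^2(c_0-I)\le\sqrt I$. Hence
\begin{equation}\label{energy}
I\gtrsim\theta^2\ell^4 .
\end{equation}
Let $\ell_0$ and $L$ be given by Lemmas \ref{cones} and \ref{half}, with $S=2$.

\emph{Case I: $\ell\le\ell_0$.} Put $\ell'=\ell/(8\ell_0)$ and let $r(z)\geq\frac14+2\ell'$. Take $A=B(z,\ell')$ and $\Psi=\Phi/\sup_{B(z,2\ell')}|\Phi|$. The drift of $\LL$ is $O(1/\ell)$ on $B(z,2\ell')$. So $\nu$ is comparable to normalized volume. By rescaling, the Dirichlet Green function of $\ell^{-2}-\LL$ on that ball, from $z$ to points of $A$, is $\gtrsim\ell^{2-n}$. Now \eqref{ueq} and \eqref{energy} give $u(z)\gtrsim I\gtrsim\theta^2\ell^4$. Therefore
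\[
\sup_{r\geq a+2\ell'}|\Phi|^2\le(1-c\theta^2\ell^4)\sup_{r\geq a}|\Phi|^2\qquad(a\geq\tfrac14).
\]
This can be iterated $\gtrsim d/\ell$ times before reaching $x$, which proves the estimate.

\emph{Case II: $\ell>\ell_0$ and $d\geq L+1$.} Let $\gamma(0)=x$ and $\gamma(d)=y$. For $0\le a\le d-L-1$ put
\[
w=\gamma(a),\qquad A=\Omega_a\cap B(w,\ell),\qquad\Psi=\Phi\big/\sup\nolimits_{\Omega_{a+L}}|\Phi| .
\]
Since $s\le1/\ell$, \eqref{ancona} and \eqref{compare} give $G_s(\cdot,y)\asymp g_0(w,\cdot)\,G_s(w,y)$ on $A$. Consider the cone at $w$ with axis $-\dot\gamma(a)$. As $\exp_w$ expands distances, $\chi\gtrsim1$ on the part of this cone where $\delta\ell\le d(w,\cdot)\le\ell/2$. By Lemma \ref{cones}(iii), $\int_Ag_0(w,\cdot)^2\diff\mu\asymp\ell$ and $\int\chi\diff\nu\gtrsim1$. So \eqref{energy} holds.

Let $s_1^2=s^2+\ell^{-2}\le2\ell^{-2}$, and let $\Omega$ be the interior of $\Omega_{a+L}$. For $x'\in B(w,1)$, \eqref{ueq} and Lemma \ref{half}(i) give
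\begin{align*}
u(x')&\geq\int_AG_{s_1}^\Omega(x',z)\,\frac{G_s(z,y)}{G_s(x',y)}\,\big(\ell^{-2}u+|\nabla\Psi|^2\big)(z)\diff\mu(z)\\
&\gtrsim\int_Ag_0(w,\cdot)^2\,\big(\ell^{-2}u+|\nabla\Psi|^2\big)\diff\mu\ \gtrsim\ I/\ell\ \gtrsim\ \theta^2\ell^3 .
\end{align*}
By Lemma \ref{half}(ii) the same lower bound holds on all of $\Omega_a$. That is,
\[
\sup_{\Omega_a}|\Phi|^2\le(1-c\theta^2\ell^3)\sup_{\Omega_{a+L}}|\Phi|^2 .
\]
Iterate this $\lfloor(d-1)/L\rfloor\gtrsim d$ times.

\emph{Case III: $\ell>\ell_0$ and $d<L+1$.} Let $q$ be the density \eqref{density}. For a suitable phase $b$ we have $1-|\Phi(x)|=\int(1-\cos(\theta t-b))\,q(t)\diff t$. By \eqref{diag}, $q\gtrsim\ell^{-3}$ on $[\ell^2,2\ell^2]$. This interval contributes $\gtrsim\theta^2\ell^3$.
\end{proof}

\begin{corollary}\label{cumul}
For $s>0$ and $d\geq1$ we have $\kappa_1(s)\asymp d/s$ and $\kappa_2(s)\asymp d/s^3$. For each $j\geq3$, $\kappa_j(s)/\kappa_2(s)^{j/2}\to0$ uniformly as $sd\to\infty$.
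\end{corollary}

\begin{proof}
The first estimate is \eqref{Wall}. Since $|G_\omega|/G_s=1-\frac12\kappa_2\theta^2+o(\theta^2)$ as $\theta\to0$, Proposition \ref{decay} gives $\kappa_2\gtrsim d/s^3$.

For the upper bounds, apply Cauchy's estimate in the variable $\omega^2$. Let $S$ be as in Proposition \ref{high}. For $s\le S$, Proposition \ref{low} gives
\begin{equation}\label{kj}
|\kappa_j|\lesssim d\,s^{1-2j}=(d/s^3)^{j/2}\,(sd)^{1-j/2}.
\end{equation}
For $s\geq S$, the factor $\omega^{\frac{n-3}2}e^{-\omega d}$ contributes at most the same amount. The function $v_\omega$ is holomorphic for $|\omega^2-s^2|\le\frac14s^{3/2}$, so it contributes at most
\[
C\,(d/s^3)^{j/2}\,d^{-j/2}\sup_\omega|v_\omega-v_s| .
\]
The supremum is $O(d)$, and it tends to $0$ if $d$ stays bounded and $s\to\infty$. The remaining assertions follow.
\end{proof}

\section{Asymptotics for the heat kernel}

When $d\lesssim\sqrt t$, the density \eqref{density} at $s=s_*$ is not approximately Gaussian. We treat this range first.

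\begin{proposition}\label{diffusive}
Fix $R$. As $t\to\infty$, uniformly for $1\le d\le R\sqrt t$,
\[
H_t(x,y)\sim\frac{W_0(x,y)\,G_0(x,y)}{\sqrt{4\pi}\;t^{3/2}}\,\exp\Big(-\frac{W_0(x,y)^2}{4t}\Big).
\]
\end{proposition}

\begin{proof}
For $d\le3$ this is \eqref{LLT}, so let $d\geq3$. Consider the second derivative of $G_\omega$ with respect to $\omega^2$,
\[
G_\omega^{(2)}(x,y)=2\iint G_\omega(x,z)\,G_\omega(z,z')\,G_\omega(z',y)\diff\mu(z)\diff\mu(z').
\]
By Proposition \ref{decay} and \eqref{compare}, for points at distance $d'\geq1$ we have $|G_\omega|\le G_0e^{-c|\omega|d'}$. Put $s=c_1\min(|\omega|,1)$ with $c_1$ small. Then $|G_\omega|\le e^{-c|\omega|/2}G_s$ at distances at least $1$, and $|G_\omega|\lesssim G_s$ at smaller distances. One of the three distances in the integral is at least $1$. Since $G^{(2)}_s=(\kappa_2+\kappa_1^2)G_s$, Corollary \ref{cumul} gives, for $|\arg\omega|<\pi/4$,
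\begin{equation}\label{second}
|G_\omega^{(2)}|\lesssim e^{-c|\omega|/2}\,\frac d{s^3}\,(1+sd)\,e^{-csd}\,G_0\lesssim d\,|\omega|^{-3}\,G_0 .
\end{equation}

Put $a=W_0/\sqrt t\asymp d/\sqrt t$. It suffices to work along a sequence with $a\to a_0\in[0,\infty)$. For $\re\zeta>0$ let $F(\zeta)=G_{\sqrt{\zeta/t}}/G_0$. By \eqref{second}, $|F''(\zeta)|\lesssim a|\zeta|^{-3/2}$. As $F''$ is the Laplace transform of $u\mapsto u^2\,tH_{tu}/G_0$,
\begin{equation}\label{inversion}
\frac{tH_t}{a\,G_0}=\frac1{2\pi i}\int_{\re\zeta=1}e^\zeta\,\frac{F''(\zeta)}a\diff\zeta .
\end{equation}
For real $\zeta>0$, Corollary \ref{edge} gives
\[
-\frac{F'(\zeta)}a\longrightarrow\frac{e^{-a_0\sqrt\zeta}}{2\sqrt\zeta}=\int_0^\infty e^{-\zeta u}\,\frac{e^{-a_0^2/4u}}{\sqrt{4\pi u}}\diff u .
\]
The functions $F'/a$ are locally bounded in the half-plane. By Vitali's theorem they converge there, together with their derivatives. By dominated convergence, \eqref{inversion} tends to $e^{-a_0^2/4}/\sqrt{4\pi}$.
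\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The derivative of $s^2t+\log G_s$ is $2s(t-\kappa_1(s))$. By Corollary \ref{cumul}, $\kappa_1$ decreases strictly from $\infty$ to $0$. So there is a unique minimum point, given by $\kappa_1(s_*)=t$, and it satisfies $s_*\asymp d/t$ and $\kappa_2(s_*)\asymp t^3/d^2$.

To prove \eqref{asymp}, take a sequence with $d+t+t^{-1}\to\infty$. After passing to a subsequence, we are in one of two cases.

\emph{Case I: $d^2/t\to\infty$.} Then $s_*d\to\infty$. Let $T$ be a random variable whose density $q$ is \eqref{density} with $s=s_*$. Its mean is $t$. By Corollary \ref{cumul} and the method of moments, $(T-t)/\sqrt{\kappa_2}$ converges in law to a standard normal variable. By Proposition \ref{decay}, its characteristic function at $\vartheta$ is bounded in modulus by
\[
\exp\big(-c\min(\vartheta^2,\,(s_*d)^{3/4}|\vartheta|^{1/2})\big).
\]
Fourier inversion and dominated convergence give $\sqrt{\kappa_2}\,q(t)\to1/\sqrt{2\pi}$. This is \eqref{asymp}.

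\emph{Case II: $d^2/t$ is bounded.} Then $t\to\infty$ and $s_*\to0$. By Corollary \ref{edge},
\[
s_*=\frac{W_{s_*}}{2t}\sim\frac{W_0}{2t},\qquad e^{s_*^2t}G_{s_*}\sim G_0\,e^{-W_0^2/4t}.
\]
By Proposition \ref{low}, the functions $\zeta\mapsto(W_{s_*\zeta}-W_0)/d$ are holomorphic and bounded in a fixed disc around $1$. They tend to $0$ for real $\zeta$, so their derivatives at $1$ tend to $0$. Hence
\[
\kappa_2(s_*)=\frac{W_s-s\,\partial_sW_s}{4s^3}\Big|_{s=s_*}\sim\frac{W_0}{4s_*^3}\sim\frac{2t^3}{W_0^2},
\]
and \eqref{asymp} follows from Proposition \ref{diffusive}.

The quotient of the two sides of \eqref{asymp} is positive, continuous and $\Gamma$-invariant. By cocompactness it is bounded above and below wherever $d+t+t^{-1}$ is bounded. This proves \eqref{bounds}.
\end{proof}

We turn to quotients. Fix $R$ and $S$, and let $d(o,x)\le R$, $0<s\le S$ and $d=d(o,y)\geq R+1$. The gradient bound in Proposition \ref{low} and Cauchy's estimate give
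\begin{equation}\label{shift}
|\kappa_j(s;x,y)-\kappa_j(s;o,y)|\lesssim s^{1-2j}.
\end{equation}
For $j=1$ this says that $\log(G_s(x,y)/G_s(o,y))$ is uniformly Lipschitz in $s\in[0,S]$. By Lemma \ref{strong}(i),
\begin{equation}\label{martin}
G_s(x,y)/G_s(o,y)=k_s(x,\xi_y)\,\big(1+O(e^{-cd})\big)\qquad(0\le s\le S).
\end{equation}
So $k_s(x,\xi)\asymp1$, and it is Lipschitz in $s$ and continuous in $\xi$.

\begin{proof}[Proof of Theorem \ref{ratio}]
Let $\tilde s=s_*(t+\tau,x,y)$. Both $s_*$ and $\tilde s$ are $\asymp d/t$, hence bounded. By \eqref{shift}, $|\kappa_1(\tilde s;o,y)-\kappa_1(s_*;o,y)|\lesssim1/s_*$. Since $-\partial_s\kappa_1=2s\kappa_2\asymp d/s^2$, we get $|\tilde s-s_*|\lesssim s_*/d$. Then \eqref{shift} with $j=2$ and \eqref{kj} with $j=3$ give
\[
\kappa_2(\tilde s;x,y)=\kappa_2(s_*;o,y)\,(1+O(1/d)).
\]
The quotient of $\min_se^{s^2(t+\tau)}G_s(x,y)$ by $\min_se^{s^2t}G_s(o,y)$ lies between the values of $e^{s^2\tau}G_s(x,y)/G_s(o,y)$ at $\tilde s$ and at $s_*$. These differ by a factor $1+O(1/d)$. Now \eqref{quot} follows from \eqref{asymp} and \eqref{martin}.

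Consider a sequence with $t_j\to\infty$, and pass to a subsequence. If $y_j$ converges in $\M$, the limit is given by \eqref{LLT}. If $y_j\to\xi\in\partial\M$ and $s_*\to s<\infty$, it is given by \eqref{quot}. If $s_*\to\infty$ and $\tau<0$, then \eqref{harnack} and \eqref{bounds} give
\[
H_{t+\tau}(x,y)\lesssim H_{t+\tau/2}(o,y)\lesssim e^{s_*^2\tau/2}H_t(o,y),
\]
so the limit is $0$. All these cases occur: as $y\to\xi$, take $t=\kappa_1(s;o,y)$ for $s>0$, $t=d^2$ for $s=0$, and $t=\sqrt d$ for the zero limit.
\end{proof}

\section{Asymptotics for operators subordinated to the heat semigroup}

Each kernel in Theorem \ref{mass} has the form $\psi_t=\int_0^\infty h_u\,\eta_t(\mathrm du)$, with $\eta_t$ a probability measure. For $h_t$ it is the Dirac mass at $t$. For $Q_t^\sigma$ its density is $c_\sigma t^{2\sigma}u^{-1-\sigma}e^{-t^2/4u}$; see \cite{ST}. For $P^\alpha_t$ it is the one-sided stable law, whose density for $u\le t^{2/\alpha}$ is comparable to
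\[
t^{\frac1{2-\alpha}}\,u^{-\frac{4-\alpha}{4-2\alpha}}\exp\big(-c_\alpha t^{\frac2{2-\alpha}}u^{-\frac\alpha{2-\alpha}}\big);
\]
see \cite{GS}. From these expressions, for every fixed $V>0$,
\begin{equation}\label{escape}
\int_0^V(1+u^{-n/2})\,\eta_t(\mathrm du)=o\big(\eta_t([V+1,V+2])\big)\qquad\text{as }t\to\infty .
\end{equation}
For the heat kernel the left side simply vanishes when $t>V$.

\subsection{Bounds for the Poisson kernel}
The next estimate extends the rank one case of \cite{AJ} (for $\sigma=\frac12$) and of \cite{BP}.

\begin{corollary}\label{poisson}
Fix $0<\sigma<1$. For all $t>0$ and $d\geq1$,
\[
Q_t^\sigma(x,y)\asymp\frac{t^{2\sigma}\,d}{(t+d)^{2+\sigma}}\ \min_{0\le s\le\sqrt{\lambda_0}}e^{-t\sqrt{\lambda_0-s^2}}\,G_s(x,y).
\]
\end{corollary}

\begin{proof}
By \eqref{bounds}, $Q_t^\sigma\asymp t^{2\sigma}d\int_0^\infty u^{-\frac52-\sigma}e^{\phi(u)}\diff u$, where
\[
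\phi(u)=\min_s\big((s^2-\lambda_0)u+\log G_s\big)-\frac{t^2}{4u}.
\]
With $s_*=s_*(u,x,y)$ we have
\[
\phi'(u)=s_*^2+\frac{t^2}{4u^2}-\lambda_0,\qquad-\phi''(u)=\frac1{\kappa_2(s_*)}+\frac{t^2}{2u^3}\asymp\frac{(t+d)^2}{u^3}.
\]
So $\phi$ has its maximum at a point $u_0\asymp t+d$, and $\phi(u_0)-\phi(u)\asymp(u-u_0)^2/u$. The integral is therefore $\asymp u_0^{-2-\sigma}e^{\phi(u_0)}$.

At $u_0$ we have $\kappa_1(s_*)=u_0=t/(2\sqrt{\lambda_0-s_*^2})$. Hence $s_*$ is a critical point of $\log G_s-t\sqrt{\lambda_0-s^2}$, with critical value $\phi(u_0)$. This function is convex in $s^2$, so the critical value is its minimum.
\end{proof}

\subsection{The critical region}
From now on $h_t$, $H_t$, $G_s$ and $\psi_t$ have their first variable at $o$, and $d=d(o,y)$.

\begin{lemma}\label{critical}
The limit \eqref{sp} exists, with $s_p>0$ for $p<2$ and $s_p=0$ for $p\geq2$. For $0<\varepsilon<1$ let
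\[
Z_t=\{y:\ d\geq1,\ |s_*(t,o,y)-s_p|\geq\varepsilon\}.
\]
Then there is $\delta>0$ such that $\|H_t\|_{L^p(Z_t)}\lesssim e^{(s_p^2-\delta)t}$ for $t\geq1$.
\end{lemma}

\begin{proof}
By \eqref{diag}, for $t\geq1$ we have $\|H_t\|_p\gtrsim t^{-3/2}$, and $\|H_t\|_p\lesssim1$ if $p\geq2$. So $s_p=0$ for $p\geq2$.

For $p<2$, tile $\M$ by the Dirichlet cells $F_{o'}$ of the points $o'\in\Gamma o$. By \eqref{harnack}, for $t,u\geq1$,
\[
H_{t+u+2}(o,y)\gtrsim\sum_{o'}\Big(\sup_{F_{o'}}H_t\Big)H_u(o',y).
\]
The $p$-th power of the sum is at least the sum of the $p$-th powers, so $\|H_{t+u+2}\|_p\gtrsim\|H_t\|_p\|H_u\|_p$. The limit exists by Fekete's lemma.

For every $p$, Minkowski's inequality shows that $g_s\in L^p$ when $s>s_p$. If $p<2$ and $s$ is small, then $g_s^p\gtrsim g_0^2$, by \eqref{compare} and $g_0\lesssim e^{-cd}$. Since $g_0\notin L^2$ by Lemma \ref{cones}(i), we get $s_p>0$.

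Let $s_p<s_1<s_p+\varepsilon/2$ and $y\in Z_t$. Consider the numbers $s$ between $s_1$ and $s_*$ with $\varepsilon/6\le|s-s_1|\le\varepsilon/3$. They lie in $[\varepsilon/6,s_p+1]$, at distance at least $\varepsilon/6$ from $s_*$. As $-s\,\partial_s\log\kappa_1\asymp1$ and $\kappa_1(s_*)=t$, they satisfy
\[
|t-\kappa_1(s)|\gtrsim t+\kappa_1(s)\gtrsim t+d .
\]
Integrating $2s(t-\kappa_1(s))$ from $s_*$ to $s_1$ gives
\[
e^{s_*^2t}G_{s_*}\le e^{s_1^2t}\,G_{s_1}\,e^{-2\delta(t+d)},
\]
with $\delta>0$ independent of $s_1$. Choose $s_1$ with $s_1^2\le s_p^2+\delta$, and use \eqref{bounds} and $g_{s_1}\in L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
The function $M_pf$ is bounded, by \eqref{martin} and \eqref{harnack}. Fix a small $\varepsilon>0$. If $p<2$, take $\varepsilon<s_p/2$ and add $B(o,1)$ to $Z_t$. Since $s_p>0$, Lemma \ref{critical} remains true with a smaller $\delta$.

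We claim that there are $C$, independent of $\varepsilon$, and $U=U(\varepsilon)$ such that
\begin{equation}\label{inside}
|e^{u\Delta}f(y)-M_pf(y)\,h_u(y)|\le C\varepsilon\,h_u(y)\qquad(u\geq U,\ y\notin Z_{u+1}).
\end{equation}
Apply \eqref{quot} with $t=u+1$ and $\tau=-1$, to $x\in\operatorname{supp}f$ and to $o$. As $k_s$ is Lipschitz in $s$, there is $d_0$ such that
\[
\Big|\frac{h_u(x,y)}{h_u(o,y)}-k_{s_p}(x,\xi_y)\Big|\le C\varepsilon\qquad(y\notin Z_{u+1},\ d\geq d_0).
\]
If $p<2$, then $d\asymp u$ outside $Z_{u+1}$, and \eqref{inside} follows. If $p\geq2$, letting $u\to\infty$ with $y$ fixed shows that $\varphi(x,y)/\varphi(o,y)$ is also within $C\varepsilon$ of $k_0(x,\xi_y)$ for $d\geq d_0$. For $d\le d_0$ we use \eqref{LLT}. This proves \eqref{inside}.

By \eqref{harnack}, the left side of \eqref{inside} is $\lesssim h_{u+1}(y)$ for all $y$ and $u\geq1$. We use this on $Z_{u+1}$, and the bound $\|h_u\|_p\lesssim1+u^{-n/2}$ for $u\le U$. With $\lambda_p=\lambda_0-s_p^2$, Lemma \ref{critical} then gives, for all $u>0$,
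\[
|e^{u\Delta}f-M_pf\cdot h_u|\le C\varepsilon\,h_u+E_u,\qquad\|E_u\|_p\le C_\varepsilon(1+u^{-n/2})\,e^{-(\lambda_p+\delta)u}.
\]
Integrating against $\eta_t$,
\[
\|\mathcal K_tf-M_pf\cdot\psi_t\|_p\le C\varepsilon\,\|\psi_t\|_p+\int_0^\infty\|E_u\|_p\,\eta_t(\mathrm du).
\]
On the other hand, \eqref{harnack} and \eqref{sp} give, for every integer $j\geq1$,
\[
\|\psi_t\|_p\gtrsim\eta_t([j+1,j+2])\,\|h_j\|_p\geq c_\varepsilon\,\eta_t([j+1,j+2])\,e^{-(\lambda_p+\delta/2)j}.
\]
For an integer $V\geq2$, the part of the last integral over $[V,\infty)$ is therefore at most $C_\varepsilon e^{-\delta V/2}\|\psi_t\|_p$. The part over $(0,V)$ is $o(\|\psi_t\|_p)$, by \eqref{escape}. Let $t\to\infty$, then $V\to\infty$, then $\varepsilon\to0$.
\end{proof}

\subsection{Final remarks}
On a rank one symmetric space, with $\lambda_0=\rho^2$, one has $s_p=(\frac2p-1)\rho$ for $p\le2$. For $p<2$ the mass function is then the Helgason--Fourier transform of $f$ at $is_p$. For $p=1$ this is the quantity which causes the failure of \eqref{euclid} for the Poisson semigroup in \cite{P1}. Theorem \ref{mass} shows that the phenomenon does not depend on the harmonic analysis of symmetric spaces: in variable curvature the Martin kernels take the place of the exponentials.

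\end{document}
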